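# Training Over-parameterized Neural Networks of Bounded Depth is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that no polynomial amount of over-parameterization makes training tractable at constant depth. Fix any constants $L$, $C$ and $\varepsilon>0$, and consider $0/1$-labelled points of $\mathbb Z^d$ that are fit exactly by one hidden layer of $d^\varepsilon$ ReLU nodes. It is NP-hard, under randomized reductions, to find a ReLU network with $L$ layers and $d^C$ nodes that does noticeably better than guessing. Hence, unless $\mathrm{NP}=\mathrm{RP}$, shallow ReLU networks cannot be learned even weakly by a polynomial time algorithm that outputs ReLU networks of constant depth. For polynomially bounded weights and squared loss, the hardness extends to the usual smooth activations, softmax attention and layer normalization. If NP has no randomized quasi-polynomial algorithms, the result for ReLU networks holds up to depth $2^{(\log d)^{1-\varepsilon}}$, even when the labels come from only $(\log d)^\varepsilon$ nodes.

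**Keywords:** NP-hardness, neural network, over-parameterization, PAC learning, moment matrix

## 1. Introduction

A neural network computes a function $f:\mathbb R^d\to\mathbb R$ by alternating affine maps with a nonlinear activation, most often the ReLU $[t]_+=\max(t,0)$. In the training problem we receive data $\{(x^i,y^i)\}_{i=1}^N$ and look for weights that make each $f(x^i)$ close to $y^i$.

**Complexity of training a prescribed architecture.** Blum and Rivest [8] proved that training three threshold nodes is NP-hard. Boob, Dey and Lan [9] proved the same for three ReLU nodes. Later work treated any number of nodes in one hidden layer [12] and fixed input dimension [11], and established $\exists\mathbb R$-completeness [5].

**Over-parameterized networks.** In these theorems the architecture is prescribed. In practice one may train a much wider and deeper network than the data require, and this can change the complexity. It is observed in [9] that $N$ first-layer nodes can fit $N$ distinct points in polynomial time, and that paper asks what happens at smaller widths. A network with one node per point only memorizes the data. For learning, the relevant question is the following.

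> Suppose that a small network fits the data. Can we efficiently find a good network if we allow more layers and polynomially many more nodes?

**Related literature.** Under cryptographic or average-case assumptions the answer is no, whatever form the hypothesis takes [18, 20, 10]. There are barriers to deriving such a general statement from NP-hardness [2], and the known NP-hardness results concern much weaker hypotheses than deep networks. They cover intersections of halfspaces [1], functions of a constant number of halfspaces [17], and polynomial thresholds of constant degree [6]. Hirahara [16] allows general programs, but with a subpolynomial increase in size. We know of no earlier NP-hardness result that allows both an arbitrary constant depth and an arbitrary polynomial size. One obstacle is that these networks contain all $\mathrm{TC}^0$ circuits.

Our proof borrows from three sources.

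- Witness encryption in generic groups hides a message under noise that an NP witness can cancel. Barta, Ishai, Ostrovsky and Wu [3] base this on sparse vectors. Hair and Sahai [15] base it on low-rank matrices, with a bounded search at decryption. Our two reductions use these two kinds of noise.
- Guruswami, Ren and Tang [14] show that moment matrices of unsatisfiable Boolean systems have large rank. Lemma 4.2 is a quantitative version over the reals.
- Telgarsky [22] shows that shallow networks cannot oscillate quickly. This is why lower bounds are possible on integer inputs without proving them for $\mathrm{TC}^0$.

A generic group adversary can only test linear forms for zero. A network can also compare numbers, multiply them and apply analytic functions. The main new step is to stack independent copies of the noise at separated scales, and to prove that each layer of a network gets past only a bounded number of scales.

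**Main Contributions.**

- *NP-hardness at every constant depth and polynomial size* (Theorem 3.1, Corollary 3.2). The data are noiseless and have polynomially bounded integer coordinates, yet it is hard to beat a constant predictor. The result covers ReLU networks with arbitrary real weights. With polynomially bounded weights it also covers smooth networks and transformers.
- *The range of widths asked about in [9]* (Corollary 3.3). Beating a guess remains NP-hard with $N^{1-\varepsilon}$ weights.
- *Almost polynomial depth* (Theorem 3.4). Under a stronger worst-case assumption, the depth may be $2^{(\log d)^{1-\varepsilon}}$ while the network generating the data has sublogarithmic size.

## 2. Notation and Definitions

Let $\Sigma$ be a finite set of activation functions. A *network over $\Sigma$ of depth $L$* has its nodes arranged in hidden layers $1,\dots,L$, some of which may be empty. Each node outputs $\tau(a)$, where $\tau\in\Sigma$ and the *pre-activation* $a$ is an affine function of $x$ and of the nodes in earlier layers. The output $f(x)$ is an affine function of $x$ and of all nodes. The *size* is the number of nodes, and biases count as weights. As in [9], a *$k$-ReLU NN* is a function
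$$\Big[w_0+\sum_{j=1}^k w_j[a_j(x)]_+\Big]_+$$
with $a_1,\dots,a_k$ affine.

For a data set or distribution with labels in $\{0,1\}$, put
$$\operatorname{err}(f)=\Pr\big[\mathbf 1\{f(x)\ge 1/2\}\ne y\big],\qquad \operatorname{sq}(f)=\mathbb E\min\{1,(f(x)-y)^2\}.$$
Constant functions achieve $\operatorname{err}\le 1/2$ and $\operatorname{sq}\le 1/4$. A lower bound on $\operatorname{sq}$ is also a lower bound on the mean squared error.

An activation is *piecewise polynomial* if finitely many breakpoints cut $\mathbb R$ into open intervals on each of which it is a polynomial. Continuity is not required, so threshold nodes are included.

**Definition 2.1 (Tame activation).** A function $\tau:\mathbb R\to\mathbb R$ is *tame* if there are a finite nonempty set $Z\subset\mathbb R$ and an integer $\kappa\ge1$ such that:

1. $|\tau(t)-\tau(t')|\le\kappa(1+|t|+|t'|)^\kappa|t-t'|$ for all $t,t'$.
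2. For every $t\notin Z$, some holomorphic function on the open disc with centre $t$ and radius $\operatorname{dist}(t,Z)/\kappa$ agrees with $\tau$ at the real points of the disc and is bounded by $\kappa(1+|t|)^\kappa$.

Both conditions persist when $\kappa$ is increased. Given $\Sigma$, we use one $\kappa$ for all its members, large enough to also bound $|Z|$, $|\tau(0)|$ and the number of breakpoints.

**Observation 1.** ReLU, sigmoid, tanh, softplus, GELU, SiLU, $t^2$, $e^{-|t|}$, $(1+|t|)^{-1}$ and $(1+|t|)^{-1/2}$ are tame with $Z=\{0\}$. Indeed, each extends from either half-line to the sector $|\arg(\pm z)|<\pi/6$ with polynomial growth.

These activations give products and regularized layer normalization in constant depth. They also give the softmax of scores $v_1,\dots,v_r$. Put
$$\pi_i=\Big[1-\sum_j[v_j-v_i]_+\Big]_+,\qquad \bar v=\sum_i\pi_iv_i\Big/\sum_i\pi_i .$$
Then $\sum_i\pi_i\ge1$ and $\max_i v_i-1<\bar v\le\max_i v_i$. So $e^{v_i-\bar v}=e\cdot e^{-|v_i-\bar v-1|}$, and these numbers have sum at least $1$. Both divisions can therefore be done with $(1+|t|)^{-1}$.

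Consider a transformer with constantly many layers, polynomial size, and tokens that are affine in $x$. Suppose that its weights and inverse normalization constants are polynomially bounded. By the above, it is a tame network of constant depth and polynomial size with polynomially bounded weights.

## 3. Main Results

**Theorem 3.1.** *Fix a finite set $\Sigma$, integers $L,C\ge1$ and $\varepsilon\in(0,1)$. There is a randomized polynomial time reduction from positive 1-in-3 SAT to data sets in $\mathbb Z^d\times\{0,1\}$, with coordinates of magnitude $d^{O(1)}$, that has the following properties.*

*If the instance is satisfiable, the data are always fit exactly by a ReLU network with one hidden layer, at most $d^\varepsilon$ nodes, and weights in $\{-2,-1,0,1\}$.*

*If it is unsatisfiable, then with probability at least $0.99$, every network $f$ over $\Sigma$ of depth $L$ and size at most $d^C$ satisfies:*

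*(a) $\operatorname{err}(f)\ge\frac12-d^{-C}$, if its activations are piecewise polynomial;*

*(b) $\operatorname{sq}(f)\ge\frac14-d^{-C}$, if its activations are tame and its weights have magnitude at most $d^C$.*

Each example is its label plus a sum of random vectors of very different magnitudes. A satisfying assignment gives a short list of linear forms, one of which cancels all these vectors. If there is no satisfying assignment, every linear form is very likely to be dominated by the largest vector. The first layer of a ReLU network is then affine on a ball containing all remaining possibilities. We repeat the argument with the next vector and the next layer. Section 4 gives the details.

**Corollary 3.2.** *Fix $L\ge1$ and $\varepsilon\in(0,1)$, and assume $\mathrm{NP}\ne\mathrm{RP}$. Consider examples from an arbitrary distribution on $\mathbb Z^d$, with $0/1$ labels computed by one hidden layer of at most $d^\varepsilon$ ReLU nodes with weights in $\{-2,-1,0,1\}$. No algorithm running in time polynomial in $d$ and the bit length of the examples can, with probability $2/3$, output a ReLU network of depth $L$ with error at most $\frac12-1/\operatorname{poly}(d)$.*

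We can also measure the network against the number of data points.

**Corollary 3.3.** *Fix $L\ge2$ and $\varepsilon\in(0,1/3)$. For data sets of $N$ points in dimension at most $N^{\varepsilon/2}$, it is NP-hard under randomized reductions to distinguish these two cases:*

- *some $k$-ReLU NN with $k\le N^\varepsilon$ fits the data exactly;*
- *every ReLU network of depth $L$ with at most $N^{1-\varepsilon}$ nonzero weights has error at least $\frac12-\varepsilon$.*

A $k$-ReLU NN has $k(d+2)+1$ weights. Training it is therefore NP-hard throughout $N^\varepsilon\le k\le N^{1-2\varepsilon}$, even if we only ask to beat a guess. At $k=N$ it takes polynomial time [9]. Both corollaries are proved in Appendix A.6.

A different source of noise allows far greater depth and far fewer generating nodes.

**Theorem 3.4.** *Fix $\varepsilon\in(0,1)$ and assume $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(2^{(\log n)^{O(1)}})$. Consider examples from an arbitrary distribution on $\mathbb Z^d$, with $0/1$ labels computed by a $k$-ReLU NN with $k\le(\log d)^\varepsilon$ and weights in $\{-2,\dots,2\}$. No algorithm running in time polynomial in $d$ and the bit length of the examples can, with probability $2/3$, output a ReLU network of depth at most $2^{(\log d)^{1-\varepsilon}}$ with error at most $\frac12-1/\operatorname{poly}(d)$.*

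The proof is in Appendix A.7.

## 4. Training Over-parameterized Networks is NP-hard

**Definition 4.1 (Positive 1-in-3 SAT).** We are given a set $\mathcal G$ of polynomials of the form $z_i+z_j+z_l-1$. We must decide whether they have a common zero in $\{0,1\}^n$.

This problem is NP-complete [21]. We may assume that $n$ exceeds any given constant. The reduction turns an unsatisfiable instance into random vectors of the following kind.

**Definition 4.2 (Mask).** Let $B\ge1\ge\delta>0$. A random vector $\xi\in\mathbb Z^m$ is a *$(B,\delta,\sigma)$-mask* if $\|\xi\|_1\le B$ always, and
$$\Pr\big[|\langle\lambda,\xi\rangle-\theta|<\delta\|\lambda\|_\infty\big]\le\sigma\qquad\text{for all }\lambda\in\mathbb R^m\setminus\{0\},\ \theta\in\mathbb R.$$

### 4.1. Reduction

The construction depends on constants $T,R\ge2$, which we fix at the end. Put $Q=(2n+1)^{4R}$.

Let $\mathcal P$ be the space of functions on $\{0,1\}^n$ of degree at most $4R$. We identify a function with its coefficient vector in the monomials $z^S=\prod_{i\in S}z_i$. A *term* is a product of literals $z_i$ or $1-z_i$ in distinct variables. Let $\mathcal U$ be the set of terms with at most $2R$ literals, including the empty term $1$. Each of $\dim\mathcal P$, $|\mathcal U|$ and $|\mathcal G||\mathcal U|$ is at most $Q$.

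An example has one *block* in $\mathcal P$ for each $b\in\{0,\dots,Q^2-1\}^T$. Its dimension is thus $m\le Q^{2T+1}$. For each $t\le T$ and each $b$, draw
$$p_t=\sum_{U\in\mathcal U}\alpha_UU,\qquad q_{t,b}=\sum_{U\in\mathcal U}\beta_UU,\qquad r_{t,b}=\sum_{g\in\mathcal G,\,U\in\mathcal U}\beta'_{g,U}\,gU .$$
Every polynomial gets fresh independent coefficients. The $\alpha$'s are uniform in $\{0,\dots,Q-1\}$, and the $\beta$'s and $\beta'$'s are uniform in $\{1,\dots,Q^R\}$. Note that $p_t$ is shared by all blocks. Let $\xi_t\in\mathbb Z^m$ have blocks
$$\xi_{t,b}=(p_t-b_t)\,q_{t,b}+r_{t,b}.\tag{1}$$

A product of two members of $\mathcal U$ has $\ell_1$ norm at most $Q$, and so does each $gU$. Hence $\|\xi_{t,b}\|_1\le 2Q^{R+4}+Q^{R+2}\le Q^{R+5}$. Put
$$B=Q^{2T+R+5},\qquad \delta_0=5^{-R}(2R)^{-4R},\qquad \delta=\delta_0/4,\qquad \sigma=2Q^{-R}.$$
Then $\|\xi_t\|_1\le B$. Let $e$ be the vector whose blocks all equal the constant function $1$, so that $\|e\|_1\le B$.

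Take integer *scales* $s_1,\dots,s_{T+1}$ with
$$s_{T+1}=1,\qquad s_t\ge\Gamma s_{t+1},\qquad\text{where }\Gamma=16\lceil B/\delta\rceil^2.\tag{2}$$
To generate an example, draw a uniform label $y\in\{0,1\}$ and fresh $\xi_1,\dots,\xi_T$, and put
$$x=ye+\sum_{t=1}^Ts_t\xi_t.\tag{3}$$

We begin with the forward direction, proved in Appendix A.1.

**Lemma 4.1.** *If $\mathcal G$ is satisfiable, then one fixed ReLU network with one hidden layer of $3Q^{2T}$ nodes and weights in $\{-2,-1,0,1\}$ outputs $y$ on every example (3).*

The reverse direction has two steps. We show that the $\xi_t$ are masks, and then that masks hide the label from networks of bounded depth.

#### 4.1.1. Unsatisfiable Instances and Masks

We view each block of $\lambda\in\mathbb R^m$ as a linear functional on $\mathcal P$. Evaluation at a satisfying assignment is a functional that vanishes on every $gU$ and whose moment matrix $(\lambda(UV))_{U,V\in\mathcal U}$ has rank one. For an unsatisfiable instance, no functional comes close to having both properties.

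**Lemma 4.2.** *Suppose that $\mathcal G$ is unsatisfiable. Let $\lambda$ be a linear functional on $\mathcal P$ with $\max_S|\lambda(z^S)|=1$. Then one of the following holds.*

*(i) $|\lambda(gU)|\ge\delta_0$ for some $g\in\mathcal G$ and $U\in\mathcal U$.*

*(ii) There are distinct $U_1,\dots,U_R\in\mathcal U$ and $V_1,\dots,V_R\in\mathcal U$ such that*
$$\max_j\Big|\sum_iv_i\,\lambda(U_iV_j)\Big|\ge\delta_0\|v\|_\infty\qquad\text{for all }v\in\mathbb R^R.$$

**Lemma 4.3.** *If $\mathcal G$ is unsatisfiable, then $\xi_1,\dots,\xi_T$ are independent $(B,\delta,\sigma)$-masks.*

These lemmas are proved in Appendices A.2 and A.3. The dimension is at most $Q^{2T+1}$, while $\sigma=2Q^{-R}$. By increasing $R$ we can therefore make $\sigma$ smaller than any fixed inverse power of the dimension.

#### 4.1.2. From Masks to Networks

Until the proof of Theorem 3.1, let $\xi_1,\dots,\xi_T$ be any independent $(B,\delta,\sigma)$-masks in $\mathbb Z^m$. Let $e$ be any vector with $\|e\|_1\le B$, and let the examples be given by (2) and (3).

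For $0\le t\le T$, define
$$c_t=\sum_{u\le t}s_u\xi_u,\qquad \mathcal B_t=\{x\in\mathbb R^m:\|x-c_t\|_1\le2Bs_{t+1}\}.$$
By (2), these balls are nested: $\mathcal B_0\supseteq\dots\supseteq\mathcal B_T$. The last one contains both possible examples, $c_T$ and $c_T+e$.

For $t\ge1$, call a polynomial $P$ on $\mathbb R^m$ *flat at level $t$* if
$$|P(x)-P(c_t)|\le\eta_t|P(c_t)|\quad\text{for all }x\in\mathcal B_t,\qquad\text{where }\eta_t=\frac{8Bs_{t+1}}{\delta s_t}.$$
By (2), $\eta_t\le\delta/(2B)\le1/2$. So a flat polynomial is positive throughout $\mathcal B_t$, negative throughout it, or zero throughout it.

**Lemma 4.4.** *Let $\Delta\ge1$ and $0\le t\le T-\Delta$. Fix $\xi_1,\dots,\xi_t$ and a real polynomial $P$ of degree at most $\Delta$. Then $P$ is flat at level $t+\Delta$, except with probability at most $(m+1)^{\Delta-1}\sigma$.*

**Proof.** We use induction on $\Delta$. Put $u=t+\Delta$ and $\lambda=\nabla P(c_{u-1})$, and consider the condition
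$$\|\nabla P(x)-\lambda\|_\infty\le\frac{\delta}{2B}\|\lambda\|_\infty\qquad\text{for all }x\in\mathcal B_{u-1}.\tag{4}$$
If $\Delta=1$, it always holds. If $\Delta>1$, it holds whenever all $m$ partial derivatives of $P$ are flat at level $u-1$. By induction it then fails with probability at most $m(m+1)^{\Delta-2}\sigma$.

Fix $\xi_1,\dots,\xi_{u-1}$ so that (4) holds. If $\lambda=0$, then $P$ is constant on $\mathcal B_{u-1}$ and hence flat at level $u$. Otherwise the mask property of $\xi_u$ gives, except with probability $\sigma$,
$$|P(c_{u-1})+s_u\langle\lambda,\xi_u\rangle|\ge s_u\delta\|\lambda\|_\infty .$$
By (4), $P(c_u)$ differs from $P(c_{u-1})+s_u\langle\lambda,\xi_u\rangle$ by at most $s_u\delta\|\lambda\|_\infty/2$. Thus $|P(c_u)|\ge s_u\delta\|\lambda\|_\infty/2$. For $x\in\mathcal B_u$, condition (4) also gives
$$|P(x)-P(c_u)|\le2\|\lambda\|_\infty\cdot2Bs_{u+1}\le\eta_u|P(c_u)|.$$
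Adding the two failure probabilities completes the induction. ∎

The lemma puts no restriction on the coefficients of $P$. Applying it once per layer gives the next two propositions, which are proved in Appendices A.4 and A.5. Write
$$\phi=(\kappa W+1)(m+1)^\Delta\sigma .$$

**Proposition 4.5.** *Let $f$ have depth $L$, size at most $W$, and piecewise polynomial activations with at most $\kappa$ breakpoints and degree at most $D$, where $D\ge1$. If $\Delta\ge D^L$ and $T=(L+1)\Delta$, then $\operatorname{err}(f)\ge\frac12-\phi$. The same holds with labels $1-y$.*

**Proposition 4.6.** *There are constants $\Delta_0$ and $M_0$, depending only on $\kappa$ and $L$, with the following property. Let $\Delta\ge\Delta_0$, $T=(L+1)\Delta$ and $M=(\Gamma W)^T\ge M_0$, where $W$ is a positive integer. Choose the scales by*
$$\frac{s_t}{s_{t+1}}=\begin{cases}M&\text{if }\Delta\text{ divides }t,\\ \Gamma&\text{otherwise.}\end{cases}\tag{5}$$
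*Let $f$ have depth $L$ and tame activations, with size and weight magnitudes at most $W$. Then $\operatorname{sq}(f)\ge\frac14-2M^{-1/2}-\phi$.*

**Proof of Theorem 3.1.** Let $D\ge1$ bound the degrees of the piecewise polynomial members of $\Sigma$. Choose constants in this order:
$$\Delta=\max(D^L,\Delta_0),\quad T=(L+1)\Delta,\quad K=\lceil(2T+1)/\varepsilon\rceil,\quad R=(2C+\Delta+1)K .$$
Put $d=Q^K$ and $W=d^C$, and use the scales (5). Pad the examples (3) with zero coordinates to dimension $d$. The padding does not affect what a network can compute on them. Examples can be sampled in polynomial time, and their coordinates are at most $2Bs_1=d^{O(1)}$ in magnitude. The reduction outputs $N$ independent examples, where $N$ is a sufficiently large polynomial in $d$.

Since $3Q^{2T}\le d^\varepsilon$, the satisfiable case follows from Lemma 4.1.

Now let $\mathcal G$ be unsatisfiable. We have $\sigma=2d^{-2C-\Delta-1}$, so $\phi\le d^{-C}/4$ for large $n$. Also $2M^{-1/2}\le d^{-C}/4$. By Lemma 4.3 and Propositions 4.5 and 4.6, the bounds (a) and (b) hold for the distribution (3), with $d^{-C}/2$ in place of $d^{-C}$.

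It remains to show that the empirical losses are uniformly within $d^{-C}/2$ of the true losses. There are at most $\exp(\operatorname{poly}(d))$ ways to assign layers and activations to the nodes. In case (a), each resulting class has VC dimension $\operatorname{poly}(d)$ [13], so the VC uniform convergence theorem applies. In case (b), condition 1 of Definition 2.1 shows by induction on the layers that the output on any example is a $d^{O(1)}$-Lipschitz function of the weights. It is then enough to apply Hoeffding's inequality to a grid of $\exp(\operatorname{poly}(d))$ weight vectors. In both cases polynomially many examples suffice. ∎

## 5. Discussion

At any fixed depth, polynomial over-parameterization does not remove the NP-hardness of training. This holds for noiseless data, and even when the goal is only to beat a constant predictor.

Our reductions need the restriction on depth. The scales (5) are even for $t\le T$, so the label is the parity of one coordinate of magnitude $d^{O(1)}$. This parity is computed by $O(\log d)$ folds $v\mapsto|v-2^j|$. Merging $\log d$ folds at a time gives a ReLU network of size $O(d)$ and of some constant depth $L'>L$. So the same data sets, although one hidden layer suffices to express them, are NP-hard to train on at depth $L$ and trivial to fit at depth $L'$. Here depth helps in finding a network even though it is not needed for representing one.

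For the same reason, our results do not apply to learners that first expand the coordinates in binary, and they do not conflict with the barriers of [2]. Two questions remain open. Does Theorem 3.1 hold on $\{0,1\}^d$? Can the three-node networks of [8, 9] be learned in polynomial time when the hypothesis is unrestricted?

## Appendix A. Proofs of Auxiliary Results

### A.1. Proof of Lemma 4.1

Let $z$ be a satisfying assignment. Let $u_b(x)$ be the value of block $b$ of $x$ at $z$. This is a linear form in $x$ with coefficients $z^S\in\{0,1\}$. Since $r_{t,b}(z)=0$,
$$u_b(x)=y+\sum_ts_t\,\xi_{t,b}(z),\qquad \xi_{t,b}(z)=(p_t(z)-b_t)\,q_{t,b}(z).$$
Each $\xi_{t,b}(z)$ is an integer of magnitude at most $B$. We have $q_{t,b}(z)\ge1$ because $1\in\mathcal U$, and $0\le p_t(z)<Q^2$.

For the block $b=(p_1(z),\dots,p_T(z))$ we get $u_b=y$. For any other block, let $t$ be the least index with $\xi_{t,b}(z)\ne0$. Then
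$$|u_b|\ge s_t-B(s_{t+1}+\dots+s_{T+1})\ge s_t-2Bs_{t+1}\ge2.\tag{6}$$
The function $h(u)=[u]_+-2[u-1]_++[u-2]_+$ equals $1$ at $u=1$ and vanishes at every other integer. Hence $\sum_bh(u_b(x))=y$. ∎

### A.2. Proof of Lemma 4.2

Choose $S$ to maximize $|\lambda(z^S)|(2R)^{-|S|}$, and put $\mu=|\lambda(z^S)|$. Then $\mu\ge(2R)^{-4R}$, and $|\lambda(z^{S\setminus\{l\}})|\le\mu/(2R)$ for every $l\in S$.

**Case 1: $|S|\ge R$.** Partition $S$ into $S'$ and $S''$ with $|S''|=\min(|S|,2R+1)$. Then $|S'|\le2R-1$. Choose distinct $l_1,\dots,l_R\in S''$, and put
$$U_i=z^{S'\cup\{l_i\}},\qquad V_j=z^{S''\setminus\{l_j\}}.$$
These terms belong to $\mathcal U$. On the cube, $U_jV_j=z^S$ and $U_iV_j=z^{S\setminus\{l_j\}}$ for $i\ne j$. If $|v_j|=\|v\|_\infty$, then
$$\Big|\sum_iv_i\lambda(U_iV_j)\Big|\ge\Big(\mu-\frac{(R-1)\mu}{2R}\Big)\|v\|_\infty\ge\frac\mu2\|v\|_\infty .$$
So (ii) holds.

**Case 2: $|S|<R$.** Suppose that (i) fails. We claim that if $U\in\mathcal U$ and $|\lambda(U)|\ge5\delta_0$, then for some $l$ both $|\lambda(Uz_l)|$ and $|\lambda(U(1-z_l))|$ are at least $|\lambda(U)|/5$.

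Put $\rho_l=\lambda(Uz_l)/\lambda(U)$. If the claim is false, each $\rho_l$ is at distance less than $1/5$ from some $z^*_l\in\{0,1\}$. Each $g\in\mathcal G$ is affine, so $g(\rho)=\lambda(gU)/\lambda(U)$, which has magnitude less than $1/5$. Therefore $|g(z^*)|<4/5$. Since $g(z^*)$ is an integer, it is zero. Thus $z^*$ satisfies $\mathcal G$, a contradiction.

Start with $z^S$ and apply the claim $R-1$ times. Each time, set one half aside and continue with the other. This produces terms $U_1,\dots,U_R$ with pairwise disjoint supports, each having at most $2R-2$ literals. Every term encountered satisfies $|\lambda(U)|\ge5^{-(R-1)}\mu\ge5\delta_0$. With $V_j=U_j$, the matrix $(\lambda(U_iV_j))$ is diagonal with entries $\lambda(U_i)$. So (ii) holds. ∎

### A.3. Proof of Lemma 4.3

Independence and the norm bound were noted in Section 4.1. Let $\|\lambda\|_\infty=1$ and $\theta\in\mathbb R$. Choose a block $b$ with $\|\lambda_b\|_\infty=1$, and apply Lemma 4.2 to $\lambda_b$. We must bound the probability that $\langle\lambda,\xi_t\rangle$ lies in the open interval $I$ of length $\delta_0/2$ centred at $\theta$.

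Suppose that (i) holds. Fix every random coefficient except $\beta'_{g,U}$ in $r_{t,b}$. Its $Q^R$ choices give values of $\langle\lambda,\xi_t\rangle$ that are at least $\delta_0$ apart. At most one lies in $I$.

Suppose that (ii) holds. Fix the coefficients of $p_t$ other than those of $U_1,\dots,U_R$, and consider the vector
$$\big(\lambda_b((p_t-b_t)V_j)\big)_{j\le R}.$$
Any two of the $Q^R$ remaining choices give vectors at $\ell_\infty$ distance at least $\delta_0$. So, except with probability $Q^{-R}$, some coordinate $j$ has magnitude at least $\delta_0/2$.

Fix such a $p_t$ and $j$, and fix every other coefficient except $\beta_{V_j}$ in $q_{t,b}$. Its $Q^R$ choices give values of $\langle\lambda,\xi_t\rangle$ that are at least $\delta_0/2$ apart. At most one lies in $I$. The total probability is at most $2Q^{-R}$. ∎

### A.4. Proof of Proposition 4.5

We show the following by induction on $\ell$, provided that no application of Lemma 4.4 fails. On $\mathcal B_{\ell\Delta}$, each node in the first $\ell$ layers equals a polynomial of degree at most $D^\ell$ that is determined by $\xi_1,\dots,\xi_{\ell\Delta}$. The case $\ell=0$ is vacuous.

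Consider a node in layer $\ell+1$. On $\mathcal B_{\ell\Delta}$ its pre-activation equals a polynomial $P$ of degree at most $D^\ell$, determined by the same masks. Apply Lemma 4.4 with $t=\ell\Delta$ to $P-\zeta$ for each breakpoint $\zeta$. On $\mathcal B_{(\ell+1)\Delta}$, either $P$ is constantly equal to a breakpoint or it stays within one piece of the activation. So the node equals a polynomial of degree at most $D^{\ell+1}$ there.

Finally, apply the lemma with $t=L\Delta$ to the polynomial that equals $f-1/2$ on $\mathcal B_{L\Delta}$. It follows that $f$ predicts the same label at $c_T$ and $c_T+e$.

We used the lemma at most $\kappa W+1$ times, so this conclusion holds with probability at least $1-\phi$ over the masks. The label is uniform and independent of the masks. Hence the error is at least $(1-\phi)/2$. ∎

### A.5. Proof of Proposition 4.6

We follow A.4, replacing each activation by a Taylor polynomial. The degree needed must not depend on $\Delta$. The scales (5) ensure this, because the whole range of the data is a power of $M$ that depends only on $L$. Throughout, $M_0$ is large in terms of $\kappa$ and $L$.

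**Constants.** We have $W^2\le M$ and $s_1\le\Gamma^TM^{L+1}\le M^{L+2}$. So $\|x\|_1\le M^{L+3}$ on $\mathcal B_0$. If $\Delta$ divides $t$, then $\eta_t\le\Gamma/M\le M^{-1/2}$.

Every tame activation satisfies $|\tau(v)|\le\kappa+\kappa(1+|v|)^{\kappa+1}$. By induction on the layers, all pre-activations on $\mathcal B_0$ are at most $M^A$ in magnitude, for some integer $A=A(\kappa,L)$.

Put $E=\kappa(A+1)+2$. For arguments of magnitude at most $M^A+1$, the Lipschitz constant and the holomorphic bound in Definition 2.1 are both at most $M^{E-2}$. Define
$$J=3E(L+2),\qquad \Delta_0=J^L,\qquad \epsilon_\ell=M^{-E(L+1-\ell)}.$$

**Hidden layers.** We show the following by induction on $\ell\le L$, provided that no application of Lemma 4.4 fails. On $\mathcal B_{\ell\Delta}$, each node in the first $\ell$ layers is within $\epsilon_\ell$ of a polynomial of degree at most $J^\ell$ that is determined by $\xi_1,\dots,\xi_{\ell\Delta}$.

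Consider a node $\tau(a)$ in layer $\ell+1$. There is such a polynomial $P$ with $|a-P|\le W^2\epsilon_\ell\le M\epsilon_\ell\le1$ on $\mathcal B_{\ell\Delta}$. Therefore
$$|\tau(a)-\tau(P)|\le M^{E-1}\epsilon_\ell .$$
Apply Lemma 4.4 to $P-\zeta$ for each $\zeta\in Z$, and put $v_0=P(c_{(\ell+1)\Delta})$. On $\mathcal B_{(\ell+1)\Delta}$ we obtain
$$|P-v_0|\le M^{-1/2}\operatorname{dist}(v_0,Z).$$

If $v_0\in Z$, then $\tau(P)$ is constant on this ball. Otherwise $|P-v_0|$ is at most $M^{-1/3}$ times the radius of the disc in Definition 2.1. By Cauchy's estimates, the Taylor polynomial of $\tau$ at $v_0$ of degree $J$, evaluated at $P$, differs from $\tau(P)$ by at most
$$M^{E-2}\sum_{j>J}M^{-j/3}\le M^{E-J/3}=\epsilon_0 .$$
In both cases the node is within $M^{E-1}\epsilon_\ell+\epsilon_0\le\epsilon_{\ell+1}$ of a polynomial of degree at most $J^{\ell+1}$. This completes the induction.

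**Output.** On $\mathcal B_{L\Delta}$, the output is within $M\epsilon_L\le1/M$ of a polynomial of degree at most $\Delta$. One more application of Lemma 4.4 makes this polynomial flat at level $T$.

Put $f_y=f(c_T+ye)$. If $|f_0|>1$ or $|f_1-1|>1$, the loss averaged over $y$ is at least $1/2$. Otherwise
$$|f_1-f_0|\le\frac2M+M^{-1/2}\Big(1+\frac1M\Big)\le4M^{-1/2},$$
and the average loss is
$$\frac{f_0^2+(1-f_1)^2}{2}\ge\frac{(1-(f_1-f_0))^2}{4}\ge\frac14-2M^{-1/2}.$$
We used Lemma 4.4 at most $\kappa W+1$ times, so the total failure probability is at most $\phi$. ∎

### A.6. Proofs of Corollaries 3.2 and 3.3

**Corollary 3.2.** Suppose that such a learner exists. Choose $C$ so that, on examples with at most $d$ bits per coordinate, it runs for at most $d^C$ steps and has advantage greater than $d^{-C}$. Apply Theorem 3.1 with this $C$. Its coordinates have $O(\log d)$ bits, which is at most $d$ for large $n$.

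Run the learner for $d^C$ steps on the uniform distribution over the data. Accept if it outputs a ReLU network of depth $L$ whose error on the data is less than $\frac12-d^{-C}$. A satisfiable instance is accepted with probability at least $2/3$. Any output has size at most $d^C$, so an unsatisfiable instance is accepted with probability at most $0.01$. Thus $\mathrm{NP}\subseteq\mathrm{BPP}$, which implies $\mathrm{NP}=\mathrm{RP}$ [19]. ∎

**Corollary 3.3.** Use the distribution from the proof of Theorem 3.1 with $C=\lceil2/\varepsilon\rceil$, and draw $N=d^C$ examples. Then $d\le N^{\varepsilon/2}$. In the satisfiable case, adding an outer ReLU to the network of Lemma 4.1 gives the required $k$-ReLU NN.

In the unsatisfiable case, let $w=N^{1-\varepsilon}$. A network with at most $w$ nonzero weights has at most $w\le d^C$ nodes that affect its output. Its error on the distribution is therefore at least $\frac12-1/N$.

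Such networks have $N^{O(w)}$ possible wirings, each of VC dimension $O(wL\log w)$ [4]. By Sauer's lemma they produce at most $\exp(O(w\log^2N))=e^{o(N)}$ labellings of any $2N$ points. The VC theorem shows that, with probability $1-o(1)$, all their empirical errors are at least $\frac12-\varepsilon$. ∎

### A.7. Proof of Theorem 3.4

We use the following result of Bhattiprolu, Guruswami, Lee and Ren [7, Theorem 1.1(b)]. Fix $\varepsilon'>0$, put $\gamma=2^{(\log n)^{1-\varepsilon'}}$, and assume $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(2^{(\log n)^{O(1)}})$. The input is an integer $s\ge1$ and a subspace $V\subseteq\mathbb R^n$, given as the kernel of an integer matrix $H$ of polynomial bit length. Then no randomized polynomial time algorithm distinguishes these two cases:

- **Yes:** $V$ contains a nonzero $v\in\{0,1\}^n$ with at most $s$ ones.
- **No:** every nonzero vector of $V$ has at least $\gamma s$ nonzero coordinates.

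**Construction.** Take $\varepsilon'=\varepsilon/2$, and put
$$G=\lfloor\sqrt\gamma\rfloor,\quad k_0=\lfloor(\log n)^\varepsilon/3\rfloor,\quad d=k_0n,\quad L=\lfloor2^{(\log d)^{1-\varepsilon}}\rfloor,\quad T=L+1 .$$
For large $n$ we have $T\le\sqrt G$. Let $a\ge1$ bound the magnitudes of the entries of $H$, and put $\delta_0=(na)^{-n}$ and $\delta=\delta_0/2$.

Each $\xi_t\in\mathbb Z^d$ has $k_0$ independent blocks of length $n$. To draw a block, select each unit vector independently with probability $1/(sG)$. Then take a linear combination of the selected unit vectors and all rows of $H$, with independent coefficients uniform in $\{1,\dots,2^n\}$. We have $\|\xi_t\|_1\le B$ for some $B=2^{\operatorname{poly}(n)}$ with $B\ge k_0$.

For $j\le n$, let $e$ have the $j$-th unit vector in every block. Let $\mathcal D_j$ be the distribution of $(x,1-y)$, where $x$ is given by (3) with $s_t=\Gamma^{T+1-t}$. Its examples have polynomial bit length.

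**Yes case.** Choose $j$ with $v_j=1$, and let $u_b$ be the inner product of $v$ with block $b$ of $x$. Call a block *clean* if it is orthogonal to $v$ in each of $\xi_1,\dots,\xi_T$. A clean block has $u_b=y$. Any other block has $|u_b|\ge2$, as in (6). If some block is clean, then
$$\Big[1-\sum_bh(u_b)\Big]_+=1-y .$$
The left side is a $3k_0$-ReLU NN, and $3k_0\le(\log d)^\varepsilon$.

The rows of $H$ are orthogonal to $v$. So a block fails to be clean only if it selects a unit vector in the support of $v$ at some level, which has probability at most $T/G$. The probability that no block is clean is thus at most $G^{-k_0/2}=n^{-\omega(1)}$. Hence $\mathcal D_j$ is within total variation distance $n^{-\omega(1)}$ of a distribution labelled exactly by this network.

**No case.** Let $\lambda\in\mathbb R^n$ have $\|\lambda\|_\infty=1$. We claim that either $\|H\lambda\|_\infty\ge\delta_0$, or at least $\gamma s$ coordinates of $\lambda$ have magnitude at least $\delta_0$.

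Suppose not. Take the rows of $H$ together with the unit vectors of the coordinates where $|\lambda_i|<\delta_0$. They span $\mathbb R^n$, because a vector orthogonal to all of them lies in $V$ and has fewer than $\gamma s$ nonzero coordinates. Each has inner product less than $\delta_0$ in magnitude with $\lambda$. Cramer's rule, applied to $n$ independent ones, gives $\|\lambda\|_\infty<n!\,a^{n-1}\delta_0\le1$, a contradiction.

Now let $\lambda\in\mathbb R^d$ have $\|\lambda\|_\infty=1$, and apply the claim to a block of norm $1$. Except with probability $(1-1/(sG))^{\gamma s}\le e^{-G}$, some vector used in this block of $\xi_t$ has inner product at least $\delta_0$ in magnitude with $\lambda$. Fixing everything but its coefficient, as in A.3, shows that $\xi_t$ is a $(B,\delta,\sigma)$-mask with
$$\sigma=e^{-G}+2^{-n}=n^{-\omega(1)}.$$
Apply Proposition 4.5 with $D=\Delta=\kappa=1$. For every $j$, each ReLU network of depth $L$ and polynomial size has error at least $\frac12-n^{-\omega(1)}$ on $\mathcal D_j$.

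**Conclusion.** Suppose that the learner exists. Run it on each $\mathcal D_j$ for its polynomial time bound. Estimate the error of every output of depth at most $L$ on polynomially many fresh examples. In the Yes case, with probability at least $2/3-o(1)$, some output has inverse polynomial advantage. In the No case, none does. This distinguishes the two cases in randomized polynomial time, contradicting [7]. ∎
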